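\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{teo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{quest}[lemma]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}

\title[Compact hyperbolic manifolds that are not hybrids]{Compact hyperbolic manifolds \\ that are not hybrids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension $n\geq 4$ we construct compact hyperbolic manifolds that cannot be cut into arithmetic pieces along totally geodesic hypersurfaces, even in a finite cover. In particular they are not commensurable with arithmetic manifolds, with reflection orbifolds, or with the gluings of Gromov -- Piatetski-Shapiro and their successors.

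Each example contains a branched hypersurface $N$, with four sheets meeting at angles $\alpha,\beta,\pi-\alpha,\pi-\beta$. The holonomy of $N$ is not arithmetic, and yet $N$ is disjoint from every closed immersed totally geodesic hypersurface.
\end{abstract}

\maketitle

\section{Introduction}

This paper is devoted to the following result.

\begin{teo}\label{main:teo}
In every dimension $n\geq 4$ there are infinitely many pairwise non-commensurable compact hyperbolic manifolds that are not commensurable with any hybrid.
\end{teo}

Let us explain the statement. A \emph{hypersurface} of a compact hyperbolic manifold $M=\Gamma\backslash\Hy^n$ will always be closed, immersed and totally geodesic: it is the image of a hyperplane whose stabiliser in $\Gamma$ acts cocompactly on it. The \emph{holonomy} of a path-connected subset of $M$ is the image of its fundamental group in $\Gamma$.

Following Vinberg \cite{Vi}, a lattice in $\mathrm{Isom}(\Hy^n)$ is \emph{quasi-arithmetic} if it is virtually contained in the group of $\ell$-points of a form of $\mathrm{Isom}(\Hy^n)$ that is defined over a totally real number field $\ell\subset\R$ and is compact at all the other real places. Arithmetic lattices are quasi-arithmetic. We call a group of isometries \emph{subarithmetic} if it has a finite-index subgroup contained in a quasi-arithmetic lattice.

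\begin{defn}
A compact hyperbolic manifold is a \emph{hybrid} if it contains finitely many hypersurfaces, possibly none, such that every component of the complement of their union has subarithmetic holonomy.
\end{defn}

The definition is generous on purpose: the hypersurfaces may cross themselves and each other at any angle, and the pieces may be simply connected. Finite covers of hybrids are hybrids. So are:
\begin{itemize}
\item all arithmetic and quasi-arithmetic manifolds;
\item the manifolds that cover a Coxeter polytope (cut along the mirrors);
\item the non-arithmetic manifolds of Gromov -- Piatetski-Shapiro \cite{GPS}, Raimbault \cite{Ra}, and Gelander -- Levit \cite{GL};
\item the manifolds with short systole of Agol \cite{Ag}, Belolipetsky -- Thomson \cite{BT}, and Bergeron -- Haglund -- Wise \cite{BHW};
\item the manifolds glued from arithmetic pieces with right-angled corners, such as the hyperbolisations of flat manifolds in \cite{BRR}.
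\end{itemize}
As far as we know, every compact hyperbolic manifold of dimension $n\geq4$ constructed until now is commensurable with a hybrid. Fisher, Lafont, Miller and Stover \cite{FLMS} have separated some low-dimensional reflection groups from the gluings of \cite{GPS,Ag}, but both families lie in this class. Dimension three is different, since non-arithmetic manifolds with no totally geodesic surfaces are available there \cite{MR}.

Gromov and Piatetski-Shapiro asked in 1988 whether every hyperbolic manifold, at least in high dimension, has a ``nice'' partition into subarithmetic pieces \cite[Section 0.4]{GPS}. They left the word ``nice'' undefined. Theorem \ref{main:teo} gives a negative answer for all $n\geq 4$ when the walls are required to be totally geodesic hypersurfaces, as they are in all the examples above.

\subsection*{Outline of the proof}
Our starting point is the \emph{Y-shaped piece} that Martelli, Riolo and Slavich \cite{MRS} used to build non-spin hyperbolic manifolds. They first assemble an abstract branched hypersurface, made of totally geodesic sheets with a common boundary $\Sigma$ of codimension two, and only afterwards fill the sectors between the sheets with hyperbolic manifolds with corners. The branching lets the piece carry something that no totally geodesic submanifold can carry. For them this is an odd self-intersection. For us it is a change of arithmetic structure along walls that do not close up.

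We fix the field $k=\Q(\sqrt2)$ and prove the following.

\begin{teo}\label{N:teo}
For every $n\geq 4$ and every prime $p\geq5$ there is a compact hyperbolic $n$-manifold $M$ that contains a compact connected branched hypersurface $N$ such that:
\begin{enumerate}
\item no hypersurface of $M$ meets $N$;
\item the holonomy of $N$ is not subarithmetic.
\end{enumerate}
Distinct primes give non-commensurable manifolds.
\end{teo}

The piece $N$ has four sheets along its branch locus, and the sectors between them have angles
$$\alpha,\quad \beta,\quad \pi-\alpha,\quad \pi-\beta$$
in this cyclic order. These are the angles at a vertex of a flat-foldable origami, as described by Kawasaki and Justin (see \cite{Hu}). No sheet is the continuation of another one. We fill the sectors with four arithmetic blocks, all defined over $k$. Since $\sin\alpha/\sin\beta\notin k$, the $k$-structure changes each time we cross a sheet, and this gives (2).

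The same change forces a hypersurface of $M$ that crosses a sheet to do so orthogonally. This is a version with corners of the \emph{angle rigidity} of \cite{FLMS}. By a theorem of Mozes and Shah \cite{MS}, only finitely many orthogonal positions are possible, and we can list them before building the blocks. In front of each position we place a \emph{screen}, that is, an ordinary Gromov -- Piatetski-Shapiro wall that the hypersurface would hit obliquely. This gives (1).

The blocks cannot be closed up by colouring and mirroring as in \cite{MRS}, because the mirrors would be hypersurfaces. We use subgroup separability instead, an alternative that is mentioned in \cite{MRS} and credited there to Reid. The gluing of hyperbolic sectors around a submanifold of codimension two goes back to Gromov and Thurston \cite{GT}.

\subsection*{Conclusions}
In terms of lattices, Theorem \ref{main:teo} has this consequence.

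\begin{cor}
For every $n\geq4$ there are infinitely many commensurability classes of cocompact lattices in $\mathrm{Isom}(\Hy^n)$ that contain no quasi-arithmetic lattice, no reflection group, and no fundamental group of a gluing of arithmetic pieces along totally geodesic boundaries.
\end{cor}

We point out two limits of the result. Our manifolds do split into subarithmetic pieces if pleated walls are allowed, so that broader reading of the question in \cite{GPS} is not settled here. They also contain some hypersurfaces away from $N$, for instance the screens. There are only finitely many by \cite{BFMS}, but we do not know how to remove them all.

\begin{quest}
Is there a non-arithmetic compact hyperbolic manifold of dimension $n\geq4$ with no hypersurface at all?
\end{quest}

\subsection*{Structure of the paper}
We build $M$ and $N$ in Section \ref{construction:section}, relying on three lemmas that are proved in Section \ref{lemmas:section}. Section \ref{hyp:section} shows that the hypersurfaces of $M$ avoid $N$. In Section \ref{final:section} we compute some traces and deduce Theorems \ref{N:teo} and \ref{main:teo}.

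\section{The construction}\label{construction:section}

We fix $n\geq 4$ and a prime $p\geq5$, and we define two acute angles by
$$\cos\alpha=\frac{p-1}{p+1},\quad \sin\alpha=\frac{2\sqrt p}{p+1},\qquad \cos\beta=\frac35,\quad \sin\beta=\frac45.$$
The letter $\theta$ will denote any of the four angles $\alpha,\pi-\alpha,\beta,\pi-\beta$. Note that $\cos\theta$ is rational.

We set $\theta_0=\frac12\min\{\alpha,\beta,\frac\pi2-\alpha,\frac\pi2-\beta\}$. The local-to-global principle for quasi-geodesics \cite[Chapter 3]{CDP} gives constants $w,\kappa>0$ with the following property.
\begin{itemize}
\item[($*$)] Suppose that a broken geodesic in $\Hy^n$ has all its angles $\geq\theta_0$, and that all its segments except possibly the first and the last have length $\geq w$. Then its length is at most $\kappa$ times the distance between its endpoints.
\end{itemize}

\subsection{Arithmetic lattices}
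Let $\mathcal O=\Z[\sqrt2]$. A quadratic space $V$ over $k$ is \emph{admissible} if it has signature $(d,1)$ and its Galois conjugate is positive definite. We write $\Hy(V)$ for the hyperbolic $d$-space of $V\otimes_k\R$. For an $\mathcal O$-lattice $L\subset V$ and an integer $m\geq3$, the group
$$\Lambda(L,m)=\{g\in\SO^+(V) : gx-x\in mL \ \text{ for all } x\in L\}$$
is a torsion-free cocompact arithmetic lattice of simplest type. If $z\in V$ has positive norm, its stabiliser acts cocompactly on the hyperplane $z^\perp$.

We will use the following combination of the separability of geometrically finite subgroups, due to Bergeron, Haglund and Wise \cite{BHW}, and of Scott's topological criterion \cite{Sc}.

\begin{teo}\label{sep:teo}
Let $G<\Lambda=\Lambda(L,m)$ be convex cocompact. Every compact subset of $G\backslash\Hy(V)$ embeds in $\Lambda'\backslash\Hy(V)$ for some finite-index subgroup $\Lambda'<\Lambda$ that contains $G$.
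\end{teo}

\subsection{The cross}
Let $V_0=k^{n-1}$ carry the form $-\sqrt2x_0^2+x_1^2+\dots+x_{n-2}^2$. Let $U=V_0\oplus ku$, where $u$ is a unit vector orthogonal to $V_0$. For an integer $m\geq3$ we put
$$\Delta=\Lambda(\mathcal O^{n-1}\oplus\mathcal Ou,\,m),\qquad \Delta_0=\{\delta\in\Delta:\delta u=u\},$$
$$Y=\Delta\backslash\Hy(U),\qquad \Sigma=\Delta_0\backslash\Hy(V_0).$$
These two manifolds are compact, of dimension $n-1$ and $n-2$.

As in Millson's work \cite{Mi}, a large level $m$ gives $\Sigma$ a wide collar in $Y$. Indeed, for $\delta\in\Delta$ we have $\langle\delta u,u\rangle=1+mt$ with $t\in\mathcal O$. The Cauchy -- Schwarz inequality for the conjugate form gives $|1+m\bar t|\leq1$, and shows that $\delta u=u$ if $t=0$. If $t\neq0$, then $|t\bar t|\geq1$ and $|\bar t|\leq 2/m$, so $|\langle\delta u,u\rangle|\geq m^2/2-1$.

We fix $m$ so large that $m^2/2-1>\cosh 2w$, and such that $m$ and all the numbers $m\cos\theta$ lie in $3\Z$. Then $\Sigma$ is embedded and two-sided in $Y$, and its lifts to $\Hy(U)$ are more than $2w$ apart. Let $F$ be the manifold obtained by cutting $Y$ along $\Sigma$. It may be disconnected. Its boundary consists of two copies $\Sigma_\pm$ of $\Sigma$, lying on the side of $\pm u$.

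The \emph{cross} is the branched hypersurface
$$X=Y_1\cup_\Sigma Y_2$$
made of two copies of $Y$ identified along $\Sigma$. Its fundamental group is $C=\Delta_1*_{\Delta_0}\Delta_2$, where $\Delta_i$ is a copy of $\Delta$.

We can realise the same cross with each of our four angles. Let
$$V_\theta=V_0\oplus ku_1\oplus ku_2,$$
where $u_1,u_2$ are unit vectors orthogonal to $V_0$ with $\langle u_1,u_2\rangle=\cos\theta$. This space is admissible. The subspace $U_i=V_0\oplus ku_i$ is a copy of $U$, and the vectors
$$\nu_1=u_2-(\cos\theta) u_1,\qquad \nu_2=u_1-(\cos\theta) u_2$$
are normal to $U_1$ and $U_2$. We record that
\begin{equation}\label{normal:eqn}
V_\theta=U_i\oplus k\nu_i,\qquad \|\nu_i\|=\sin\theta.
\end{equation}
We let $\Delta_i$ act on $U_i$ and fix $\nu_i$. The two actions agree on $\Delta_0$, so they define a representation of $C$. Its image lies in
$$\Lambda_\theta=\Lambda(\mathcal O^{n-1}\oplus\mathcal Ou_1\oplus\mathcal Ou_2,\,3),$$
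because $\delta u_2-u_2=(\cos\theta)(\delta u_1-u_1)$ for $\delta\in\Delta_1$, and symmetrically for $\Delta_2$.

The universal cover $\tilde X$ is a tree of copies of $\Hy^{n-1}$, which we call \emph{sheets}. We give it the path metric. There is an equivariant developing map $\tilde X\to\Hy(V_\theta)=\Hy^n$ that sends each sheet isometrically to a hyperplane. We denote its image by $T$.

\begin{lemma}\label{tree:lemma}
The developing map is a bi-Lipschitz embedding. Hence $C$ is a convex cocompact subgroup of $\Lambda_\theta$, and $X$ embeds in $C\backslash\Hy^n$.

Moreover, let $x\in T$ either lie on a lift of $\Sigma$, or be at distance $\geq w$ in its sheet from all such lifts. If a geodesic ray starting at $x$ makes an angle $\geq\theta_0$ with every direction of $T$ at $x$, then it meets $T$ only at $x$, and its endpoint is not in the limit set of $C$.
\end{lemma}

\subsection{Probes and screens}
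We now list the ways in which a hypersurface could possibly meet the cross. A \emph{normal hypersurface} of $F$ is a compact, connected, properly immersed, totally geodesic submanifold of codimension one that is orthogonal to $\partial F$. Its boundary may be empty.

\begin{lemma}\label{finite:lemma}
The manifold $F$ has finitely many normal hypersurfaces. Each of them contains a point at distance $\geq w$ from $\partial F$.
\end{lemma}

For every normal hypersurface $Q$ we choose such a point $x_Q$, together with a hyperplane $T_{x_Q}Q\subset T_{x_Q}Y$ tangent to $Q$. We also choose a point $x_\Sigma\in\Sigma$.

\begin{defn}
Suppose that the cross $X$ lies in a hyperbolic $n$-manifold, with angle $\theta$. A \emph{probe} is a tangent half-hyperplane of one of the following kinds:
\begin{enumerate}
\item[(a)] $T_{x_Q}Q+\R_{\geq0}\nu$, based at the copy of $x_Q$ in $Y_i$;
\item[(b)] $T_{x_\Sigma}\Sigma+\R_{\geq0}\nu$, based at $x_\Sigma$.
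\end{enumerate}
In both cases $i\in\{1,2\}$ and $\nu$ is one of the two unit normals to $Y_i$.
\end{defn}

There are finitely many probes. The next lemma puts an oblique obstacle in front of each of them.

\begin{lemma}\label{screen:lemma}
For each $\theta$ there is a finite cover $W_\theta$ of $\Lambda_\theta\backslash\Hy^n$ that contains the cross $X$ and finitely many embedded two-sided hypersurfaces, called \emph{screens}. The screens are disjoint from $X$ and from each other, and the following holds.
\begin{enumerate}
\item For every probe there is a geodesic segment $\sigma$ that starts in a direction interior to the probe, ends on a screen, and has interior disjoint from $X$ and from the screens. The hyperplane spanned by the probe, transported along $\sigma$, is neither tangent nor orthogonal to the screen.
\item Every screen $Y'$ is covered by $\Hy(U')$, for some orthogonal decomposition $V_\theta=U'\oplus kz$. It also embeds as a two-sided hypersurface, covered by $\Hy(U')$, in a compact hyperbolic $n$-manifold $W'$ with $\pi_1(W')<\SO(U'\oplus kz')$, where $z'$ is orthogonal to $U'$ and $\|z'\|=\sqrt3\,\|z\|$.
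\end{enumerate}
\end{lemma}

\subsection{Assembling the blocks}
We cut $W_\theta$ along every screen $Y'$ and insert the corresponding manifold $W'$, also cut along $Y'$. Then we cut along $X$. The result is a compact hyperbolic manifold with corners, possibly disconnected, that we call the \emph{block} of angle $\theta$.

The boundary of the block consists of four copies of $F$. The copies $F_1^\pm$ come from $Y_1$ and lie on the side of $\pm u_2$. The copies $F_2^\pm$ come from $Y_2$ and lie on the side of $\pm u_1$. There are four corners $\Sigma^{\varepsilon\eta}$, one for each sector spanned by $\varepsilon u_1$ and $\eta u_2$. At $\Sigma^{\varepsilon\eta}$ the end $\Sigma_\varepsilon$ of $F_1^\eta$ meets the end $\Sigma_\eta$ of $F_2^\varepsilon$. The dihedral angle there is $\theta$ if $\varepsilon=\eta$, and $\pi-\theta$ otherwise.

A block thus behaves like a rhombus, and we glue four of them as in a $2\times 2$ tiling of a torus. For $a,b\in\Z/2\Z$ let $B_{ab}$ be the block of angle $\theta_{ab}$, where
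$$\theta_{00}=\alpha,\qquad\theta_{11}=\pi-\alpha,\qquad\theta_{10}=\beta,\qquad\theta_{01}=\pi-\beta.$$
Using the identity of $F$, we glue
$$F_1^+\subset B_{ab}\ \text{ to }\ F_1^-\subset B_{a,b+1},\qquad F_2^+\subset B_{ab}\ \text{ to }\ F_2^-\subset B_{a+1,b}.$$
The sixteen corners are identified in four cycles
$$\Sigma^{++}\subset B_{ab},\quad \Sigma^{-+}\subset B_{a+1,b},\quad \Sigma^{--}\subset B_{a+1,b+1},\quad \Sigma^{+-}\subset B_{a,b+1}.$$
The return map of each cycle is the identity of $\Sigma$, and the angles along it are
$$\theta_{ab},\qquad \pi-\theta_{a+1,b},\qquad \theta_{a+1,b+1},\qquad \pi-\theta_{a,b+1}.$$
Opposite angles are supplementary. Up to rotating and reversing the cycle, the angles are $\alpha,\beta,\pi-\alpha,\pi-\beta$. Their sum is $2\pi$, so we obtain a compact hyperbolic manifold without boundary.

We define $N$ to be a connected component of the union of the boundaries of the blocks, and $M$ to be the component of the glued manifold that contains $N$.

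\section{Proofs of the lemmas}\label{lemmas:section}

\subsection{Proof of Lemma \ref{tree:lemma}}
A shortest path in $\tilde X$ is a broken geodesic that changes sheet along distinct lifts of $\Sigma$. Its intermediate segments therefore have length $>2w$.

Consider a break point. By the first variation formula, the two unit vectors pointing along the path away from this point have the form $v+se$ and $-v+se'$. Here $v$ is tangent to $\Sigma$, we have $0\leq s\leq1$, and $e,e'$ are unit normals to $\Sigma$ in the two sheets. In $\Hy^n$ their scalar product is
$$-\|v\|^2\pm s^2\cos\theta\leq|\cos\theta|\leq\cos\theta_0.$$
So ($*$) applies to the developed path, and the developing map is bi-Lipschitz. The group $C$ acts freely, properly and cocompactly on $\tilde X$, and the first part of the lemma follows.

For the second part, let $q$ be a point of the ray and let $y\in T$. We go from $q$ to $x$ along the ray, and then to $y$ along a shortest path in $T$. This broken geodesic also satisfies ($*$), hence $d(q,y)\geq d(q,x)/\kappa$. The ray does not meet $T$ again, and its distance from $T$ tends to infinity. Since $C$ is convex cocompact, every ray that ends in its limit set stays at bounded distance from $T$. This concludes the proof. \qed

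\subsection{Proof of Lemma \ref{finite:lemma}}
We need the following well-known case of the equidistribution theorem of Mozes and Shah \cite[Theorem 1.1]{MS}; see also \cite{FLMS,BFMS}. It follows from that theorem because $\SO^+(d-1,1)$ is generated by unipotents and is a maximal connected subgroup of $\SO^+(d,1)$.

\begin{teo}\label{MS:teo}
Let $Z$ be a compact hyperbolic manifold of dimension $d\geq3$, and let $\mathcal U$ be a non-empty open subset of its bundle of tangent hyperplanes. All but finitely many hypersurfaces of $Z$ have a tangent hyperplane in $\mathcal U$.
\end{teo}

Let $Z$ be the double of a component of $F$. It has dimension $n-1\geq3$. Let $\mathcal U$ consist of the tangent hyperplanes whose geodesic extension crosses $\partial F$ somewhere transversely and not orthogonally. This set is open and non-empty. A normal hypersurface extends by doubling to a hypersurface of $Z$ with no tangent hyperplane in $\mathcal U$. There are finitely many of these, and $\partial F$ cuts each of them into finitely many parts. This proves the first assertion.

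Let $Q$ be a normal hypersurface. If $Q$ meets $\partial F$, we follow a geodesic of $Q$ orthogonal to $\partial F$ for time $w$, and we reach the required point. Otherwise $Q$ lifts to a hyperplane of $\Hy(U)$ that is not a lift of $\Sigma$. Such a hyperplane is not contained in the open $w$-neighbourhood of any single lift of $\Sigma$. These neighbourhoods are pairwise disjoint and the hyperplane is connected, so it is not contained in their union either. \qed

\subsection{Proof of Lemma \ref{screen:lemma}}
We lift the probes to half-hyperplanes $E_1,\dots,E_r$ based at points $x_1,\dots,x_r\in T$. Let $H_j\subset\Hy^n$ be the hyperplane tangent to $E_j$. Let $\Omega\subset\partial\Hy^n$ be the domain of discontinuity of $C$. In this proof, half-spaces and hyperplanes include their points at infinity.

\smallskip
\emph{The rays.} The vector $\nu$ of a probe makes an angle at least $\frac\pi2$ with $T$ in case (a), and at least $|\frac\pi2-\theta|$ in case (b). Both numbers exceed $\theta_0$. So Lemma \ref{tree:lemma} applies to all the rays from $x_j$ with direction in $E_j$ close enough to $\nu$. There are uncountably many of these rays. We can therefore choose one ray $\lambda_j\subset H_j$ for each $j$ so that the endpoints $\xi_j\in\Omega$ lie in distinct $C$-orbits.

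The group $C$ acts freely and properly discontinuously on $\Hy^n\cup\Omega$, and $T$ accumulates only on the limit set. So $\xi_j$ has a closed half-space neighbourhood $D_j$ such that all the translates $\gamma D_j$, for $\gamma\in C$ and $1\leq j\leq r$, are disjoint from each other and from $T$. The complement of the translates other than $D_j$ is convex, and it contains $x_j$ and a tail of $\lambda_j$. Hence $D_j$ is the only translate that meets $\lambda_j$.

\smallskip
\emph{The screens.} At a point of $\lambda_j$, consider the hyperplane whose normal bisects the direction of $\lambda_j$ and a normal of $H_j$. If the point is far enough along the ray, this hyperplane lies in the interior of $D_j$. We perturb it slightly to a hyperplane $H'_j=z_j^\perp$ with $z_j\in V_\theta$. It still lies in the interior of $D_j$, it crosses $\lambda_j$ transversely, and it is not orthogonal to $H_j$. Let $\sigma_j$ be the segment of $\lambda_j$ from $x_j$ to $H'_j$. We write $V_\theta=U'_j\oplus kz_j$ for the orthogonal decomposition.

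Let $D'_j$ be the closed half-space opposite to $D_j$. The stabiliser of $z_j$ in $\Lambda_\theta$ has limit set $\partial H'_j$, which is disjoint from $D'_j$. So only finitely many of its elements $\delta$ are such that $\delta D'_j$ meets $D'_j\cup\sigma_j$. By residual finiteness, the stabiliser has a finite-index subgroup $\Delta'_j$ in which only the identity does so.

We also let $\Delta'_j$ act on the admissible space $U'_j\oplus kz'_j$ by fixing $z'_j$, where $\|z'_j\|^2=3\|z_j\|^2$. After passing to a further finite-index subgroup, we may suppose that $\Delta'_j$ lies in a group $\Lambda(L'_j,3)$ of this space.

\smallskip
\emph{The cover.} We remove the interiors of all the $D_j$ from $C\backslash\Hy^n$, and the interior of $D'_j$ from $\Delta'_j\backslash\Hy^n$. We glue what remains along the hyperplanes $\partial D_j=\partial D'_j$. This is Klein's combination. It produces a complete hyperbolic manifold $G\backslash\Hy^n$, where
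$$G=C*\Delta'_1*\dots*\Delta'_r<\Lambda_\theta.$$
Each of the glued parts becomes compact when its conformal boundary is added, so $G$ is convex cocompact.

The manifold $G\backslash\Hy^n$ contains the cross $X$ and the hypersurfaces $Y'_j=\Delta'_j\backslash H'_j$ as disjoint subsets. By our choices, the image of $\sigma_j$ meets their union only at its endpoints. Theorem \ref{sep:teo} embeds a compact neighbourhood of $X$, of the $Y'_j$ and of the $\sigma_j$ in a finite cover $W_\theta$ of $\Lambda_\theta\backslash\Hy^n$. This gives (1). Applying Theorem \ref{sep:teo} to $\Delta'_j<\Lambda(L'_j,3)$ gives (2). \qed

\section{The hypersurfaces of $M$}\label{hyp:section}

The goal of this section is the following.

\begin{prop}\label{avoid:prop}
No hypersurface of $M$ meets $N$.
\end{prop}

We write $M=\Gamma\backslash\Hy^n$ with $\Hy^n\subset\R^{n,1}$. We say that a hyperplane is \emph{periodic} if it covers a hypersurface of $M$.

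\subsection{The tiles}
We cut $M$ along the boundaries of the blocks and along all the copies of the screens. Each resulting part is a piece of some $W_\theta$ or some $W'$, and its dihedral angles are smaller than $\pi$. The parts therefore lift to a locally finite $\Gamma$-invariant tessellation of $\Hy^n$ by convex polyhedra, which we call \emph{tiles}. A facet of a tile covers a screen or a component of $F$. The only other proper faces are lifts of $\Sigma$.

A tile $P$ inherits a $k$-form $V_P\subset\R^{n,1}$ from the quadratic space that defines $W_\theta$ or $W'$. We have $\gamma V_P=V_{\gamma P}$ for all $\gamma\in\Gamma$.

Suppose that two tiles $P,P'$ share a facet, with unit normal $\nu$. All our gluing maps are identities, so the two tiles induce the same $k$-form $U''$ on $\nu^\perp$. By \eqref{normal:eqn} and Lemma \ref{screen:lemma} we get
\begin{equation}\label{jump:eqn}
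V_P=U''\oplus k\,a\nu,\qquad V_{P'}=U''\oplus k\,a'\nu,\qquad a'/a\notin k.
\end{equation}
Indeed, we have $\{a,a'\}=\{\sin\alpha,\sin\beta\}$ if the facet separates two blocks, and $a'/a=3^{\pm1/2}$ if it covers a screen.

\begin{lemma}\label{rational:lemma}
If a periodic hyperplane $H=z^\perp$ meets the interior of a tile $P$, then $z$ is proportional to a vector of $V_P$.
\end{lemma}
\begin{proof}
Consider the convex polyhedron $\Pi=H\cap P$. Every face of $P$ has dimension $\geq n-2$, so every face of $\Pi$ has dimension $\geq n-3\geq1$.

We claim that the ideal points of each face of $\Pi$ span the same subspace of $\R^{n,1}$ as the face itself. We argue by induction on the dimension. A face with no facets is a complete subspace of dimension $\geq1$. A face with one facet is a half-space of dimension $\geq2$. The claim is clear in both cases. A face with at least two facets is spanned by them, and we use the induction hypothesis. In particular, the ideal points of $\Pi$ span $z^\perp$.

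Let $G<\Gamma$ consist of the elements that fix $z$ and preserve $P$. Since $H$ is periodic and the tessellation is locally finite, the group $G$ acts cocompactly on $\Pi$. Its limit set is then the set of ideal points of $\Pi$. So $G$ is non-elementary, the fixed points of its loxodromic elements are dense in the limit set, and they span $z^\perp$.

These fixed points are eigenvectors with eigenvalue different from $1$, so every vector fixed by $G$ is orthogonal to them. The fixed subspace of $G$ is therefore exactly $\R z$. Since $G$ preserves $V_P$, this subspace is defined by linear equations over $k$.
\end{proof}

\subsection{Angle rigidity}
We first look at the facets, and then at the branch locus.

\begin{lemma}\label{angle:lemma}
If a periodic hyperplane $H$ crosses the interior of a facet transversely, then it is orthogonal to the facet.
\end{lemma}
\begin{proof}
The hyperplane meets the interiors of both the tiles $P,P'$ adjacent to the facet. By Lemma \ref{rational:lemma} and \eqref{jump:eqn}, it has two normal vectors
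$$z=x+sa\nu\in V_P,\qquad \mu z=x'+s'a'\nu\in V_{P'},$$
with $x,x'\in U''$, $s,s'\in k$ and $\mu\in\R\setminus\{0\}$. Transversality gives $x\neq0$, so the equality $x'=\mu x$ implies $\mu\in k$. We also have $s'a'=\mu sa$. Since $a'/a\notin k$, this forces $s=0$.
\end{proof}

\begin{lemma}\label{vertex:lemma}
If a periodic hyperplane $H$ contains a lift $S$ of $\Sigma$, then it contains a lift of a probe of kind (b).
\end{lemma}
\begin{proof}
We identify the plane normal to $S$ with $\C$, so that the four facets around $S$ become the rays of argument
$$0,\qquad\alpha,\qquad\alpha+\beta,\qquad\pi+\beta.$$
The hyperplane $H$ becomes a line $\R e^{i\psi}$.

Let $K_\theta=k(i\sin\theta)$. Then $K_\alpha=K_{\pi-\alpha}=k(i\sqrt p)$ and $K_\beta=K_{\pi-\beta}=k(i)$, so
$$K_\alpha\cap K_\beta=k.$$
Consider one of the four closed sectors. Let $\theta$ be its angle, $\rho$ the argument of either of its sides, and $P$ its tile. By \eqref{normal:eqn} we have $V_P\cap\C=e^{i\rho}K_\theta$. If the sector contains one of the two rays of our line, then
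\begin{equation}\label{sector:eqn}
e^{2i(\psi-\rho)}\in K_\theta.
\end{equation}
If the ray is a side of the sector, this holds because $e^{2i\theta}\in K_\theta$. Otherwise Lemma \ref{rational:lemma} shows that $ie^{i(\psi-\rho)}$ is a real multiple of some non-zero $\zeta\in K_\theta$, and then $e^{2i(\psi-\rho)}=-\zeta/\bar\zeta$.

We pick a closed sector containing each of the two rays. The two sectors are distinct, as their angles are smaller than $\pi$. They cannot be opposite:
\begin{itemize}
\item If they are $[0,\alpha]$ and $[\alpha+\beta,\pi+\beta]$, we apply \eqref{sector:eqn} with $\rho=0$ and $\rho=\pi+\beta$. We get $e^{2i\beta}\in K_\alpha\cap K_\beta=k$, which is false.
\item If they are $[\alpha,\alpha+\beta]$ and $[\pi+\beta,2\pi]$, we apply \eqref{sector:eqn} with $\rho=\alpha$ and $\rho=2\pi$. We get $e^{2i\alpha}\in k$, which is also false.
\end{itemize}
So the two sectors share a side, of argument $\rho$. Now \eqref{sector:eqn} gives $e^{2i(\psi-\rho)}\in k$, and hence $e^{2i(\psi-\rho)}=\pm1$. The sign $+$ is impossible, because neither sector contains the ray of argument $\rho+\pi$. Thus $H$ is orthogonal to the common facet. Since $S$ contains a lift of $x_\Sigma$, the hyperplane $H$ contains a lift of a probe of kind (b).
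\end{proof}

\subsection{Proof of Proposition \ref{avoid:prop}}
Suppose that a periodic hyperplane $H$ meets the preimage of $N$. We first show that $H$ contains a lift of a probe. By Lemma \ref{vertex:lemma} we may assume that $H$ contains no lift of $\Sigma$. Every component of $F$ has non-empty boundary, so $H$ contains no facet lying over $N$ either.

If $H$ meets a lift $S$ of $\Sigma$, it does so transversely, and hence it crosses the interiors of the four facets around $S$. By Lemma \ref{angle:lemma} its normal vector is tangent to all four, and so it is tangent to $S$. In other words, $H$ is orthogonal to every lift of $\Sigma$ that it meets.

In any case $H$ crosses the interior of some facet $\Phi$ lying over $N$, and it does so orthogonally by Lemma \ref{angle:lemma}. The set $H\cap\Phi$ is orthogonal to $\partial\Phi$. Its stabiliser acts cocompactly on it, because $H$ is periodic and the tessellation is locally finite. So $H\cap\Phi$ covers a normal hypersurface $Q$ of $F$, and $H$ contains a lift of a probe of kind (a) based at $x_Q$.

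In both cases $H$ contains a lift of the segment $\sigma$ that Lemma \ref{screen:lemma} assigns to the probe. This segment is left intact by the assembly of $M$, since its interior avoids $X$ and the screens. At its endpoint $H$ crosses a lift of a screen, transversely and not orthogonally. This contradicts Lemma \ref{angle:lemma}. \qed

\section{Proof of Theorem \ref{main:teo}}\label{final:section}

It remains to detect the change of $k$-structure in the holonomy of $N$. We use the traces of the adjoint representation of $\mathrm{Isom}(\Hy^n)$ on $\mathfrak{so}(n,1)=\wedge^2\R^{n,1}$.

\begin{lemma}\label{trace:lemma}
The following holds.
\begin{enumerate}
\item We have $\tr\Ad\gamma\in k(\sqrt3,\sqrt p)$ for all $\gamma\in\Gamma$.
\item Let $G$ be a finite-index subgroup of the holonomy of $N$. The field generated by $k$ and by the numbers $\tr\Ad\gamma$, with $\gamma\in G$, contains $\sqrt p$. Moreover, an unbounded set of these numbers lies in $k$.
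\end{enumerate}
\end{lemma}
\begin{proof}
In \eqref{jump:eqn} the ratio $a'/a$ always lies in $k(\sqrt3,\sqrt p)$. So all the spaces $V_P$ have the same span over this field. The span is preserved by $\Gamma$, and (1) follows.

For (2), choose a lift of $\Sigma$ in the component of the preimage of $N$ that is stabilised by the holonomy. Let $\Phi_1$ and $\Phi_2$ be the adjacent facets of argument $0$ and $\alpha+\beta$. Let $R_j$ be the reflection in the hyperplane of $\Phi_j$, and let $G_j$ be the stabiliser of $\Phi_j$ in $G$.

The group $G_j$ fixes the unit normal $\nu$ of $\Phi_j$. It is the fundamental group of a compact hyperbolic $(n-1)$-manifold with totally geodesic boundary, so it is Zariski dense in $\SO(\nu^\perp)$ by \cite[Section 1.7]{GPS}. Consider the decomposition
$$\wedge^2\R^{n,1}=\wedge^2\nu^\perp\oplus(\nu^\perp\wedge\nu).$$
The operator $\Ad R_j$ acts as $+1$ on the first summand and as $-1$ on the second. Since $n\geq4$, the complexifications of the two summands have no irreducible constituent in common as representations of $\SO(n,\C)$. By the density theorem for semisimple modules, $\Ad R_j$ lies in the complex linear span of $\Ad G_j$.

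The elements of $G_j$ and the reflection $R_j$ all preserve $V_P$, for a tile $P$ adjacent to $\Phi_j$. Hence $\Ad R_j$ is a linear combination of elements of $\Ad G_j$ with coefficients in $k$. It follows that $\tr\Ad(R_1R_2)$ is a $k$-linear combination of adjoint traces of elements of $G$.

On the other hand $R_1R_2$ is a rotation of angle $2(\alpha+\beta)$, so
$$\tr\Ad(R_1R_2)=\binom{n-1}2+1+2(n-1)\cos(2\alpha+2\beta).$$
The number $\cos2\alpha\cos2\beta$ is rational, while $\sin2\alpha\sin2\beta$ is a non-zero rational multiple of $\sqrt p$. This proves the first assertion of (2).

Finally, the adjoint traces of $G_1$ lie in $k$. They are unbounded along those powers of a loxodromic element whose rotational part is close to the identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{N:teo}]
Property (1) is Proposition \ref{avoid:prop}.

Suppose that the holonomy of $N$ is subarithmetic. Then it has a finite-index subgroup $G$ whose adjoint traces lie in a number field $\ell\subset\R$, and are sent to a bounded set by every embedding $\ell\to\C$ other than the inclusion. By Lemma \ref{trace:lemma} one of these traces $t$ is not in $k$. We choose an embedding $\tau\colon k\ell\to\C$ that fixes $k$ pointwise and moves $t$. Its restriction to $\ell$ is not the inclusion, and yet it fixes an unbounded set of adjoint traces of $G$. This contradiction proves (2).

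Suppose now that the manifolds built from two primes $p$ and $p'$ are commensurable. A finite-index subgroup of the holonomy of $N$ in the first manifold is then conjugate into the fundamental group of the second. Lemma \ref{trace:lemma} gives $\sqrt p\in\Q(\sqrt2,\sqrt3,\sqrt{p'})$, and so $p=p'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:teo}]
Let $M$ and $N$ be as in Theorem \ref{N:teo}. If $M$ is commensurable with a hybrid, then some finite cover $M'$ of $M$ is a hybrid. Let $N'$ be a component of the preimage of $N$ in $M'$.

Every hypersurface of $M'$ projects to a hypersurface of $M$, and so it misses $N'$. Therefore $N'$ lies in a single piece of the hybrid $M'$, and its holonomy is subarithmetic. This holonomy has finite index in that of $N$, which contradicts Theorem \ref{N:teo}. Letting the prime $p$ vary, we obtain infinitely many commensurability classes.
\end{proof}

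\end{document}
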